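# On the kernel of the quantum representations of the one-holed torus

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** In this paper we determine the kernel of the SO(3) quantum representations of the one-holed torus, at every large odd level and for a positive proportion of the boundary colours.

The setting is the following. For odd $p$, the TQFT of [BHMV] gives projective representations of mapping class groups in which the $p$-th power of every Dehn twist is trivial. It is an open problem whether these powers, together with the centre, generate the kernel. For prime $p$ the image lies in an arithmetic group [GM1], and a related problem is whether the image is itself arithmetic (see [FP], [EF]).

The mapping class group of the one-holed torus is the braid group $B_3$. Dividing it by its centre and by the $p$-th powers of twists gives the triangle group
$$\Delta_p=\langle\,\sigma,\tau\mid \sigma^2=(\sigma\tau)^3=\tau^p=1\,\rangle .$$
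The boundary colour $2c$ gives a representation
$$\rho_{p,N}:\Delta_p\longrightarrow PGL_{N+1}(\mathbf C),\qquad N=\tfrac{p-3}{2}-c .$$

**1.2.** We show that there is an absolute constant $C$ such that
$$\rho_{p,N}\ \text{ is faithful whenever }\ 1\le N\le p/C .$$
In this range the image is not arithmetic. Moreover, at the root of unity $A=e^{\pi i/p}$ the representation is projective Anosov, and in particular discrete (Theorem 5.3.2 and Corollary 5.3.3).

**1.3.** For $N=1$ one has a Burau representation, whose image is a triangle group (Funar and Kohno [FK]). At level 5, Deroin and Marché identified the representations of five small surfaces with holonomies of complex hyperbolic structures [DM].

For fixed $N$ and $p\to\infty$, Santharoubane showed that $\rho_{p,N}$ tends to the $N$-th symmetric power of $PSL_2(\mathbf Z)$ [S]. He deduced that each Anosov class has infinite order at large levels, as conjectured in [AMU]; see [D] for recent progress in higher genus. In such statements the level depends on the mapping class, so they do not describe the kernel at any one level. We know of no earlier determination of the kernel for single-colour quantum representations with infinite image and unbounded dimension.

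**1.4.** In Section 2 we realize $\rho_{p,N}$ on polynomials of degree at most $N$. There $\sigma$ acts by $z\mapsto-1/z$, and $\tau$ acts by a deformation $T$ of $z\mapsto z+1$. We then play ping-pong with the polynomials whose roots lie in a fixed disc. For fixed $N$ this is a Dehn filling argument, in the spirit of [W]. Our estimates have to be uniform in $N$, and we obtain them from the composition theorems of Walsh and Szegő (Section 3).

The difficulty lies in the powers $T^a$ with $a$ as large as $p/2$, which are not close to translations. They are governed by a truncation of Jacobi's series for $\eta^3$. In Section 4 we show that this truncation has no zeros in a strip of width about $1/N$, except near one point. Section 5 combines these facts.

**1.5.** Our result falls short of the general problem. We say nothing about the colours with $N>p/C$, or about closed surfaces, and we have not computed $C$. Some restriction on the colour is necessary, because the image is finite for $c=0$.

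## 2. The representation

### 2.1. Operators on polynomials

**2.1.1. Notation.** Let $p$ be odd and $1\le N\le(p-3)/2$. Put $\kappa=N/p$ and
$$q^u=e^{2\pi iu/p},\qquad\{u\}=q^{u/2}-q^{-u/2},\qquad\theta_u=q^{u+1/2}+q^{-u-1/2},\qquad\lambda_m=\tfrac{m(m+1)}2 .$$
Since $\theta_k-\theta_j=\{k-j\}\{k+j+1\}$, the real numbers $\theta_0,\dots,\theta_N$ are distinct. We write $\{k\}!=\{1\}\cdots\{k\}$ and $\left[{k\atop j}\right]=\{k\}!/(\{j\}!\{k-j\}!)$.

**2.1.2. Definitions.** Let $\mathcal P_N$ be the space of polynomials in $z$ of degree at most $N$. Define
$$Sz^k=(-1)^kz^{N-k},\qquad Xz^k=\theta_kz^k+\{2k\}z^{k-1}.$$
Let $T$ be the operator which acts by $q^{\lambda_m}$ on the $\theta_m$-eigenline of $X$.

Since $X$ is bidiagonal, functions of $X$ are given by divided differences:
$$\varphi(X)z^k=\sum_{j\le k}\varphi[\theta_j,\dots,\theta_k]\prod_{l=j+1}^k\{2l\}\;z^j. \tag{1}$$
Finally, let $J$ be the antilinear involution with $Jz^k=z^{N-k}$. It replaces each nonzero root $w$ of a polynomial by $1/\bar w$.

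**2.1.3. Lemma.** We have $ST^{-1}S^{-1}=JTJ$, and
$$T^{\pm1}z^k=\sum_{j\le k}(\pm1)^{k-j}\,q^{\pm k(j+1)/2}\left[{k\atop j}\right]z^j. \tag{2}$$

*Proof.* The triangular matrix $T_{jk}=q^{k(j+1)/2}\left[{k\atop j}\right]$ has diagonal entries $q^{\lambda_k}$. It commutes with $X$ if
$$(\theta_k-\theta_j)T_{jk}=\{2j+2\}T_{j+1,k}-\{2k\}T_{j,k-1}\qquad(j<k).$$
After division by $\{k-j\}T_{jk}$ this becomes the identity
$$\{k+j+1\}=q^{k/2}\big(q^{(j+1)/2}+q^{-(j+1)/2}\big)-q^{-(j+1)/2}\big(q^{k/2}+q^{-k/2}\big).$$
So this matrix is $T$. Let $\iota z^k=(-1)^kz^k$. The complex conjugate of the matrix $X$ is $\iota X\iota$, hence $\bar T=\iota T^{-1}\iota$. Both remaining formulas follow. ∎

Representations of $B_3$ by $q$-Pascal matrices of this kind also appear in [AK].

### 2.2. The TQFT

**2.2.1.** We use the following standard facts (see [BHMV], [GM2]). Let $A$ be a primitive $2p$-th root of unity. The space $V$ of the torus with one point of colour $2c$ has a basis $u_j$, with $c\le j\le(p-3)/2$. The projective action of $B_3$ on $V$ is defined over $\mathbf Q(A)$. Each simple closed curve acts on $V$ by a curve operator, equivariantly for $B_3$.

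- The operator $X_0$ of the meridian acts on $u_j$ by $-A^{2j+2}-A^{-2j-2}$.
- The Dehn twist $\tau$ in the meridian acts on $u_j$ by $(-A)^{j(j+2)}$.
- The operator $Y_0$ of the longitude is tridiagonal, and its entries next to the diagonal are nonzero.

Take $A=q^{1/2}$ and index the basis by $m=(p-3)/2-j\in\{0,\dots,N\}$. Then the eigenvalues of $X_0$ are $\theta_m$. Those of $\tau$ are $q^{\lambda_m}$, up to a common factor.

Let $\sigma\in B_3$ be the quarter turn, which exchanges the two curves. The centre of $B_3$ is generated by $\sigma^2$. It commutes with $X_0$ and $Y_0$, so it acts by scalars. Thus the projective action factors over $\Delta_p$.

**2.2.2. Proposition.** There is an isomorphism $V\cong\mathcal P_N$ under which $\rho_{p,N}(\sigma)=S$ and $\rho_{p,N}(\tau)=T$.

*Proof.* We use Terwilliger's split decomposition [Te]; a similar basis occurs in [GM2].

Let $E_k$ be the sum of the eigenlines of $X_0$ with $m\le k$, and let $e$ span $E_0$. Then $E_k$ consists of the vectors $g(Y_0)e$ with $\deg g\le k$. The space $\sigma E_{N-k}$ is the sum of the eigenlines of $Y_0$ with $m\le N-k$. Therefore
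$$U_k=E_k\cap\sigma E_{N-k}\quad\text{is the line spanned by}\quad\prod_{m>N-k}(Y_0-\theta_m)\,e .$$
These lines span $V$. They satisfy $(Y_0-\theta_{N-k})U_k=U_{k+1}$ and $\sigma U_k=U_{N-k}$. It follows that $(X_0-\theta_k)U_k=U_{k-1}$. So we can choose generators $z^k$ of the $U_k$ for which $X_0=X$, and then $\tau$ acts as $T$.

Write $\sigma z^k=s_kz^{N-k}$. Up to a scalar we have $T\sigma T=\sigma T^{-1}\sigma$. Applying this to $z^0$ shows that $Tz^N$ is proportional to $\sigma T^{-1}z^N$. By (2), the coefficients of $z^{N-k}$ in these two vectors are
$$q^{N(N-k+1)/2}\left[{N\atop k}\right]\qquad\text{and}\qquad s_k(-1)^{N-k}q^{-N(k+1)/2}\left[{N\atop k}\right].$$
Hence $(-1)^ks_k$ does not depend on $k$. ∎

## 3. Zeros of polynomials

### 3.1. Two classical theorems

We use the following results ([RS], Chapter 3). Their use for linear operators follows [BB].

**(W)** (Walsh.) Let $\ell$ be a linear form on $\mathcal P_N$ and let $\mathsf B$ be a closed disc. Suppose that $\ell((z-w)^N)\ne0$ for all $w\in\mathsf B$. Then $\ell(f)\neq0$ for every $f$ of degree $N$ with all its roots in $\mathsf B$.

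**(S)** (Szegő.) Suppose that $\sum\binom Nka_kx^k$ has no zeros in $|x|<r$, and that $\sum\binom Nkb_kx^k$ has none in $|x|<r'$. Then their composition $\sum\binom Nka_kb_kx^k$ has no zeros in $|x|<rr'$.

### 3.2. Tame functions

**3.2.1. Definition.** A holomorphic function $F$ is *$B$-tame* on a closed disc if it has no zeros there and $\max|F|\le e^{BN}\min|F|$ on that disc.

**3.2.2. Lemma.** Let $F$ be $B$-tame on $|u|\le r$, and put $\gamma=e^{-B}/8$. Let $Q\in\mathcal P_N$ interpolate $F$ at $N+1$ points of the disc $|u|\le\gamma r$, repetitions allowed. Then $Q$ has no zeros in $|u|\le\gamma r$. In particular, this holds for the Taylor polynomial.

*Proof.* On the small disc, Hermite's remainder formula gives
$$|F-Q|\le\frac1{1-\gamma}\Big(\frac{2\gamma}{1-\gamma}\Big)^{N+1}\max|F|<\min|F|.\qquad∎$$

**3.2.3. Lemma.** Let $Q,F\in\mathcal P_N$ have no zeros in the discs about $0$ of radii $\Lambda$ and $r$ respectively. If $\Lambda r\ge8N$, then
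$$|(Q(\partial)F)(0)|\ge2^{-N}|Q(0)F(0)|.$$

*Proof.* Let $Q_k$ and $F_k$ be the coefficients, and put $H(x)=\sum k!\,Q_kF_kx^k$. This is the composition of $Q$, $F$ and
$$\sum_k\binom Nk^2k!\,x^k=N!\,x^NL_N(-1/x).$$
The zeros of the Laguerre polynomial $L_N$ lie in $(0,4N)$. So by (S), $H$ has no zeros in $|x|<2$. Hence $|H(1)|\ge2^{-N}|H(0)|$. ∎

Note that $(Q(\partial)F)(0)$ involves only the Taylor polynomial of degree $N$ of $F$. So the two lemmas together apply to tame functions $F$.

### 3.3. Slow sequences

**3.3.1. Definition.** Let $K\ge2$. A sequence $\mu_0=1,\mu_1,\dots,\mu_N$ is *$K$-slow* if $\mu_j/\mu_{j-1}=e^{h(j)}$, where $h$ is holomorphic on $|u|\le KN$ and $|h|\le1/K$ there.

**3.3.2. Lemma.** For each $\eta>0$ there is a $K$, independent of $N$, with the following property. For every $K$-slow sequence, all roots of $\sum\binom Nj\mu_jx^j$ lie within $\eta$ of $-1$.

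*Proof.* We first extend $\log\mu_j$ to complex $j$. Let $\psi=\Gamma'/\Gamma$. For $|\zeta|=KN$ and $|u|\le KN/2$ put
$$d(\zeta,u)=\begin{cases}\psi(\zeta)-\psi(\zeta-u)&\text{if }\operatorname{Re}\zeta\ge0,\\ \psi(1-\zeta)-\psi(1-\zeta+u)&\text{if }\operatorname{Re}\zeta<0.\end{cases}$$
Then $d(\zeta,j)=\sum_{l=1}^j(\zeta-l)^{-1}$. The arguments of $\psi$ stay at distance at least $KN/2$ from $(-\infty,0]$, and there $\psi'=O(1/KN)$. So $d$ is bounded by an absolute constant. Hence
$$H(u)=\frac1{2\pi i}\oint_{|\zeta|=KN}h(\zeta)\,d(\zeta,u)\,\mathrm d\zeta$$
is $O(N)$ on $|u|\le KN/2$, and $e^{H(j)}=\mu_j$.

Let $Q\in\mathcal P_N$ be the polynomial with $Q(j)=\mu_j$. By 3.2.2, if $K$ is large then $Q$ has no zeros in $|u|\le\gamma KN$, for an absolute constant $\gamma>0$. Now
$$\sum_j\binom Nj\mu_jx^j=Q(\partial_s)(1+xe^s)^N\big|_{s=0}.$$
If $|x+1|\ge\eta$ then $|x/(1+x)|\le1+1/\eta$. So $(1+xe^s)^N$ is $(\log3)$-tame on a disc about $s=0$ whose radius depends only on $\eta$. By 3.2.2 and 3.2.3 the sum is nonzero once $K$ is large. ∎

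## 4. A truncated theta series

### 4.1. The statement

**4.1.1. Definition.** Put
$$F_N(t)=\sum_{m=0}^N(-1)^m(2m+1)\frac{N!\,(N+1)!}{(N-m)!\,(N+m+1)!}\,e^{it\lambda_m}.$$
We write $F_N(t)=R_N(e^{it})$. The polynomial $R_N$ has degree $\lambda_N$. Up to a constant it is $(1-x)^N$ times the Touchard–Riordan polynomial [R]. For example, $R_1=1-x$ and $R_2=(1-x)^2(1+x/2)$.

From $\lambda_m-\lambda_l=(m-l)(m+l+1)/2$ one gets two other descriptions. First,
$$F_N(t)=\text{const}\cdot\sum_{m=0}^N\frac{e^{it\lambda_m}}{\prod_{l\ne m}(\lambda_m-\lambda_l)}\qquad(0\le l\le N), \tag{3}$$
with a nonzero constant. So $F_N$ is a divided difference, and it vanishes to order exactly $N$ at $t=0$. Second,
$$R_N(x)=\sum_{m\ge0}(-1)^m(2m+1)\,x^{\lambda_m}\prod_{j>N}\Big(1-\frac{\lambda_m}{\lambda_j}\Big). \tag{4}$$
Thus $R_N$ converges on $|x|<1$, as $N\to\infty$, to Jacobi's series
$$\sum_{m\geq0}(-1)^m(2m+1)x^{\lambda_m}=\prod_{k\ge1}(1-x^k)^3 .$$

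**4.1.2. Proposition.** There are absolute constants $B,\gamma>0$ such that, for all $N\ge1$ and $0<t\le\pi$, the function $F_N$ is $B$-tame on the disc with centre $t$ and radius $\gamma\min(t,1/N)$.

We prove this for each fixed $N$ in 4.2. For large $N$ we divide $(0,\pi]$ into minor and major arcs, as in the circle method, and treat these in 4.3 and 4.4.

### 4.2. Fixed $N$

By compactness, it suffices to show that $F_N(t)/t^N$ has no zeros on $[0,\pi]$.

From (4) we get $R_{M-1}=R_M-xR_M'/\lambda_M$. If $x_j$ are the roots of $R_M$, this says
$$\frac{R_{M-1}(x)}{R_M(x)}=1-\frac1{\lambda_M}\sum_{j=1}^{\lambda_M}\frac{x}{x-x_j}.$$
Each term of the sum has real part at most $1/2$ when $|x|\le|x_j|$. So if $R_M$ has no zeros in $|x|<r$, then every zero of $R_{M-1}$ in $|x|\le r$ is a zero of $R_M$. This is Laguerre's argument for polar derivatives.

For each $r<1$, Jacobi's product shows that $R_M$ has no zeros in $|x|<r$ when $M$ is large. By descending induction, no $R_M$ has a zero in $|x|<1$.

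Now suppose that $R_N(x_0)=0$ with $|x_0|=1$. Then $R_M(x_0)=0$ for all $M\ge N$. By (3) and Newton's interpolation formula, $x_0^{\lambda_m}$ is then a polynomial in $\lambda_m$, for all $m\geq0$. This polynomial is bounded on the $\lambda_m$, hence constant, and so $x_0=1$.

### 4.3. The minor arcs

Let $\delta>0$ be a small absolute constant, and let $\nu=\lfloor\delta N\rfloor$ with $N$ large. Put $F(s)=\prod_k(1-e^{iks})^3$, so that
$$\log F(s)=-3\sum_{k\ge1}\frac1{k(e^{-iks}-1)}\qquad(\operatorname{Im}s>0).$$
Here $|e^{-iks}-1|$ is at least $k\operatorname{Im}s$, and at least $\frac2\pi\operatorname{dist}(k\operatorname{Re}s,2\pi\mathbf Z)$.

For a constant $L\ge2$, call $t$ *minor* if $|t-2\pi r/k|\ge L/N$ for all fractions $r/k$ with $k\le L$. For such $t$, splitting the sum at $k=L$ gives $\log F(s)=O(N/L)$ on the region
$$|\operatorname{Re}s-t|\le1/N,\qquad\operatorname{Im}s\ge1/(4N).$$
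We fix $L=L(\delta)$ such that $|\log F|\le\nu$ there.

Let $t$ be minor and $|t'-t|\le1/(4N)$. We have $\sum_{j>N}1/\lambda_j=2/(N+1)$. Put
$$s_0=t'+\frac{2i}{N+1},\qquad G(\lambda)=\prod_{j>N}\Big(1-\frac\lambda{\lambda_j}\Big)e^{\lambda/\lambda_j}.$$
Then (4) reads
$$F_N(t')=\sum_{m\ge0}(-1)^m(2m+1)\,G(\lambda_m)\,e^{is_0\lambda_m}. \tag{5}$$
We have $\operatorname{Im}s_0\ge3/(4N)$, so $|\log F|\le\nu$ on $|s-s_0|\le1/(2N)$. On the disc $|\lambda|\le\Lambda=\sqrt\delta\,N^2/2$ we have
$$|\log G|\le\Lambda^2\sum_{j>N}\lambda_j^{-2}\le\delta N/3\le\nu .$$

Let $Q$ be the Taylor polynomial of $G$ of degree $\nu$. We apply 3.2.2 and 3.2.3 with $\nu$ in place of $N$. This is allowed for small $\delta$, because $\Lambda/(2N)\ge\nu/(4\sqrt\delta)$. We get
$$|Q(-i\partial)F(s_0)|\ge(2e)^{-\nu}.$$
The quantity $Q(-i\partial)F(s_0)$ is the sum (5) with $G$ replaced by $Q$.

To compare the two sums, use Cauchy's estimates together with $0\le G(\lambda_m)\le1$. Treating $\lambda_m\le\Lambda/2$ and $\lambda_m>\Lambda/2$ separately, they give
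$$|G(\lambda_m)-Q(\lambda_m)|\le3e^\nu(2\lambda_m/\Lambda)^\nu .$$
Since $\lambda^\nu e^{-\lambda/(2N)}\le(2N\nu/e)^\nu$, the two sums differ by at most
$$3(8\sqrt\delta)^\nu\sum_{m\ge0}(2m+1)e^{-\lambda_m/(4N)}=O\big(N(8\sqrt\delta)^\nu\big).$$
For small $\delta$ and large $N$ we conclude that $|F_N(t')|\ge\frac12(2e)^{-\nu}$. Also $|F_N(t')|\le(N+1)^2e^{\lambda_N/(4N)}$. This proves 4.1.2 for minor $t$.

### 4.4. The major arcs

**4.4.1. Reduction.** Put $M=N+1$. The remaining points have the form
$$t=2\pi r/k+\beta/M,\qquad|\beta|\le2L,$$
where $r/k$ runs over finitely many reduced fractions. If $k=1$, then $r=0$ and $\beta>0$.

By compactness it suffices to prove the following for each such fraction and each real $\beta_0$, with $\beta_0\ge0$ if $k=1$. There are a complex disc about $\beta_0$ and a constant $B$ such that $F_N$, as a function of $\beta$, is $B$-tame on that disc for all large $N$. For $k=1$ and $\beta_0=0$ we prove this for $F_N/\beta^N$ instead.

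We use the saddle point method in the following form. Let $\mathcal C$ be a compact contour. Suppose that $g_M(u,\beta)=O(e^{M\operatorname{Re}E(u,\beta)})$ on $\mathcal C$, uniformly for $\beta$ near $\beta_0$, with $\operatorname{Re}E$ continuous. Suppose also that:

- $\operatorname{Re}E(\cdot,\beta_0)$ has a unique maximum on $\mathcal C$, at a smooth interior point $u_0$, and this maximum is nondegenerate;
- $E$ and $g_M$ are holomorphic near $(u_0,\beta_0)$, and $\partial_uE(u_0,\beta_0)=0$;
- near $(u_0,\beta_0)$, the functions $g_Me^{-ME}$ converge uniformly to a function without zeros.

For $\beta$ near $\beta_0$ one can then push $\mathcal C$ through the nearby critical point $u(\beta)$. This gives, uniformly,
$$\int_{\mathcal C}g_M\,\mathrm du=M^{-1/2}e^{ME(u(\beta),\beta)}\big(g(\beta)+o(1)\big),\qquad g(\beta)\ne0 .$$
So the integral is tame. Below we ignore nonzero factors that do not depend on $\beta$.

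**4.4.2. The case $k=1$, $\beta_0=0$.** By (3) and the residue theorem, $F_N/\beta^N$ equals
$$\oint_{|u|=1}e^{iMu}\prod_{m=0}^N(u-\beta\lambda_m/M^2)^{-1}\,\mathrm du .$$
By the midpoint rule we may take $E=iu-\int_0^1\log(u-\beta v^2/2)\,\mathrm dv$. For $\beta=0$ we have $\operatorname{Re}E=-\operatorname{Im}u$ on the circle. The conditions hold with $u_0=-i$.

**4.4.3. The case $k=1$, $\beta_0>0$.** In the same way, $F_N$ is the integral of $e^{iM\beta u}\prod_m(u-\lambda_m/M^2)^{-1}$ around $[0,\frac12]$. Now
$$E=i\beta u-\int_0^1\log(u-v^2/2)\,\mathrm dv,\qquad\partial_uE=i\beta-H(u),$$
where
$$H(u)=\int_0^1\frac{\mathrm dv}{u-v^2/2}=\frac1{\sqrt{2u}}\log\frac{\sqrt{2u}+1}{\sqrt{2u}-1},\qquad H'=-\frac H{2u}+\frac1u+\frac1{\frac12-u}.$$

Consider a line $u=x-ib$ with $b>0$. On it $\operatorname{Im}H>0$. Also $\operatorname{Re}H$ is negative for $x\le0$ and positive for $x\ge\frac12$. At a zero of $\operatorname{Re}H$, all three terms of $H'$ have positive real part. So $\operatorname{Re}H$ has exactly one zero $u_b$ on the line, and it depends continuously on $b$. For real $\beta$, the point $u_b$ is the unique maximum of $\operatorname{Re}E$ on the line, and it is nondegenerate.

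Write $H(u_b)=i\beta(b)$. Clearly $\beta(b)\to0$ as $b\to\infty$. The explicit formula shows that $\operatorname{Re}H>0$ near each point of $(0,\frac12]$. So $u_b\to0$ as $b\to0$, and then $\beta(b)\to\infty$.

Choose $b$ with $\beta(b)=\beta_0$. Let $\mathcal C$ be a large rectangle whose bottom side lies on the line. On the other three sides $\operatorname{Re}E$ is as negative as we wish. The conditions hold with $u_0=u_b$.

**4.4.4. The case $k\ge2$.** For $y=m+\frac12$ with $m\in\mathbf Z$, put $\chi(y)=(-1)^me^{2\pi ir\lambda_m/k}$. Then $\chi(-y)=\chi(y+k)=-\chi(y)$. Up to the harmless factor $e^{-i\beta/(8M)}$, the function $F_N$ equals
$$\sum_{|y|<M}y\,\chi(y)\,\phi(y)\,e^{i\beta y^2/(2M)},\qquad\phi(y)=\frac{\Gamma(M+\frac12)^2}{\Gamma(M+\frac12+y)\,\Gamma(M+\frac12-y)} .$$
Put
$$\mathcal K(y)=\frac\pi k\sum_{y_0=1/2}^{k-1/2}\frac{\chi(y_0)}{\sin(\pi(y-y_0)/k)} .$$
This function is even and has residue $\chi(y)$ at each half-integer $y$.

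Let $\xi=\pi/k$. As $\operatorname{Im}y\to+\infty$, the quotient $\mathcal K(y)/e^{i\xi y}$ tends to a nonzero multiple of the Gauss sum $\sum_{y_0}\chi(y_0)e^{-i\xi y_0}$. Since $r$ is prime to $k$, this sum has absolute value $\sqrt k$.

So $F_N$ is the integral of the odd function $y\,\mathcal K(y)\phi(y)e^{i\beta y^2/(2M)}$ over the upper half of the rectangle with corners $M(\pm1\pm ib)$, for any $b>0$. Put $y=Mu$. By Stirling's formula we may take
$$E=-\Phi(u)+\tfrac i2\beta u^2+i\xi u,\qquad\Phi(u)=(1+u)\log(1+u)+(1-u)\log(1-u).$$
On the strip $|\operatorname{Re}u|\le1$ we have $\operatorname{Re}\Phi''>0$ for $u\neq\pm1$. So for real $\beta$, the function $\operatorname{Re}E$ is strictly concave on horizontal segments and convex on vertical ones.

We look for a critical point $u=x+ib$ with $|x|<1$ and $b>0$. The equations are
$$\log\Big|\frac{1+u}{1-u}\Big|=-\beta b,\qquad\arg\frac{1+u}{1-u}=\xi+\beta x .$$
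The first gives $\beta x\le0$. Since $\xi\le\pi/2$, the second then gives $|u|\le1$. For bounded $\beta$ the solutions stay away from $\pm1$ by the first equation. They also stay away from the real axis, where the equations would force $\xi=0$. All solutions are nondegenerate, because $\Phi''\ne i\beta$. Hence the solution $i\tan(\xi/2)$ at $\beta=0$ continues to a solution $u_0=x_0+ib$ at $\beta_0$. We use this $b$ for the contour.

By concavity, $u_0$ is the unique maximum on the top side, and
$$\operatorname{Re}E(u_0)\ge\operatorname{Re}E(ib)=2b\arctan b-\log(1+b^2)-\xi b\ge2\log\cos(\xi/2)\ge-\log2 .$$
On the other hand $\operatorname{Re}E(\pm1)=-\log4$. By convexity, $\operatorname{Re}E<\operatorname{Re}E(u_0)$ on both vertical sides. So the conditions of 4.4.1 hold, and Proposition 4.1.2 is proved. ∎

## 5. The powers of a Dehn twist

In this section, "for small $\kappa$" means for $\kappa=N/p$ below a bound that does not depend on $N$.

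### 5.1. Small powers

**5.1.1. Proposition.** Given $R,\eta>0$, the following holds for small $\kappa$. Let $f$ have degree $N$, with all its roots in a closed disc $\mathsf B\subset\{|z|\le R\}$. Then all roots of $Tf$ lie within $\eta$ of $\mathsf B-1$.

*Proof.* Put $b_j=\prod_{l=1}^j\frac{\sin(\pi l/p)}{\pi l/p}$. By (2),
$$T_{jk}=\mu_j\binom kj\mu'_{k-j}\,\mu''_k,\qquad\mu_j=\frac{q^{j^2/4}}{b_j},\quad\mu'_j=\frac{q^{-j^2/4}}{b_j},\quad\mu''_j=q^{(j^2+2j)/4}\,b_j .$$
For each of these three sequences, the function $h$ of 3.3.1 is $O((1+|u|)/p)$ on $|u|\le p/2$. So for any given $K$ they are $K$-slow for small $\kappa$.

Thus $T$ is the product of three operators which preserve the degree:
$$z^j\mapsto\mu_jz^j,\qquad\sum_l\mu'_l\,\partial^l/l!,\qquad z^j\mapsto\mu''_jz^j .$$
By 3.3.2, the first and the last send $(z-w)^N$ to polynomials whose roots are $w(1+o(1))$ as $\kappa\to0$. The middle one sends it to $\sum_l\binom Nl\mu'_l(z-w)^{N-l}$, whose roots are $w-1+o(1)$. Now apply (W) to each operator in turn, followed by evaluation at a point. ∎

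### 5.2. Large powers

**5.2.1. Proposition.** There is an absolute constant $a_0\geq1$ such that the following holds for small $\kappa$. Let $f$ have degree $N$, with all its roots in $|z|\le4$, and let $a_0\le a\le p/2$. Then $T^af$ has no root in $|z|\le4$.

*Proof.* Let $f=\sum f_kz^k$ be monic, and fix $z_0$ with $|z_0|\le4$. Define two polynomials in $\theta$:
$$P(\theta)=\sum_{j=0}^Nz_0^j\prod_{l=1}^j\frac{\theta-\theta_{l-1}}{\{2l\}},\qquad P_f(\theta)=\sum_{k=0}^Nf_k\prod_{l=k+1}^N\frac{\theta-\theta_l}{\{2l\}} .$$
Multiplying a function by $\theta-\theta_l$ removes the node $\theta_l$ from its divided difference. So (1) gives
$$(T^af)(z_0)=\prod_{l=1}^N\{2l\}\cdot\sum_{m=0}^N\frac{q^{a\lambda_m}P(\theta_m)P_f(\theta_m)}{\prod_{l\ne m}(\theta_m-\theta_l)}. \tag{6}$$
The terms of $PP_f$ with $j>k$ vanish at every node, so they do not contribute.

*The polynomials $P$ and $P_f$ have no zeros near $2$.* By 3.2.2 there is an absolute constant $c_0\in(0,1)$ such that $\sum_{j\le N}x^j/j!$ has no zeros in $|x|\le c_0N$. Let $|\theta-2|=c_0\kappa$ and put $\omega=p(\theta-2)/(4\pi i)$. Then
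$$P(\theta)=\sum_{j=0}^N\mu_j\frac{(z_0\omega)^j}{j!},\qquad\frac{\mu_l}{\mu_{l-1}}=\frac{\theta-\theta_{l-1}}{\theta-2}\cdot\frac{2\pi l/p}{\sin(2\pi l/p)} .$$
For complex $l$ with $|l|\le KN$, this ratio is $1+O(K^2\kappa)$. So $\mu$ is $K$-slow for small $\kappa$. By 3.3.2 with $\eta=\frac12$, and by (S), the polynomial $\sum\mu_jx^j/j!$ has no zeros in $|x|<c_0N/2$. As $|z_0\omega|\le c_0N/\pi$, we get $P(\theta)\ne0$.

For $f=(z-w)^N$ with $|w|\le4$, the value $P_f(\theta)$ has the same form. One replaces $z_0$ by $-w$, and the ratio by
$$\frac{\theta-\theta_{l'}}{\theta-2}\cdot\frac{2\pi l'/p}{\sin(2\pi l'/p)},\qquad l'=N+1-l .$$
So $P_f(\theta)\neq0$ for these $f$. By (W) the same holds for all $f$ as in the statement.

Now shrink $z_0$ and the roots of $f$ to $0$. This deforms $P$ and $P_f$ to the constant $1$, and no zero crosses the circle. Hence $P$ and $P_f$ have no zeros in $|\theta-2|\le c_0\kappa$. Having degree at most $N$, they are $(\log3)$-tame on $|\theta-2|\le c_0\kappa/2$.

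*Changing the nodes from $\theta_m$ to $\lambda_m$.* The entire function
$$\Theta(\lambda)=2\cos\Big(\frac{2\pi}p\sqrt{2\lambda+\tfrac14}\Big)$$
satisfies $\Theta(\lambda_m)=\theta_m$. On $|\lambda|\le Np$ we have $\Theta'=-8\pi^2p^{-2}(1+O(\kappa))$. So for small $\kappa$ it maps the disc $|\lambda|\le c_0Np/200$ into $|\theta-2|\le c_0\kappa/2$. On the same disc the function
$$W(\lambda)=\frac1{\Theta'(\lambda)}\prod_{l=0}^N\frac{\Theta(\lambda)-\theta_l}{\lambda-\lambda_l}$$
is $1$-tame, and
$$W(\lambda_m)=\prod_{l\ne m}\frac{\theta_m-\theta_l}{\lambda_m-\lambda_l}.$$
Therefore $P(\Theta)P_f(\Theta)/W$ is $4$-tame on this disc.

Let $Q\in\mathcal P_N$ interpolate this function at the points $\lambda_m$, which are at most $\kappa Np$. By 3.2.2, for small $\kappa$ the polynomial $Q$ has no zeros in $|\lambda|\le c_1Np$, where $c_1>0$ is absolute. By (3) and (6),
$$(T^af)(z_0)=\text{const}\cdot Q(-i\partial)F_N(t),\qquad t=2\pi a/p,$$
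with a nonzero constant.

*Conclusion.* By 4.1.2 and 3.2.2, the Taylor polynomial of degree $N$ of $F_N$ at $t$ has no zeros within $c_2\min(t,1/N)$ of $t$, where $c_2>0$ is absolute. The product of the two radii is
$$c_1c_2\,N\min(2\pi a,\,1/\kappa).$$
This is at least $8N$ if $a_0$ is large and $\kappa$ is small. By 3.2.3, $(T^af)(z_0)\ne0$. ∎

### 5.3. Results

Let $\mathsf D$ be the closed disc with diameter $[-3,\frac12]$. Let $\mathsf D'$ be the union of $\{|z|\le\frac14\}$ and the closed disc with diameter $[-\frac52,0]$. Then $\mathsf D'$ lies in the interior of $\mathsf D$.

**5.3.1. Lemma.** The following holds for small $\kappa$ and all integers $1\le a\le p/2$. If $f$ has degree $N$ with all roots in $\mathsf D$, then $JT^af$ has degree $N$ with all roots in $\mathsf D'$.

*Proof.* The polynomial $T^af$ has degree $N$. If $a\ge a_0$, its roots satisfy $|w|>4$ by 5.2.1. If $a<a_0$, apply 5.1.1 a total of $a$ times, with $R=a_0+4$ and $\eta=1/(10a_0)$. This shows that its roots satisfy $\operatorname{Re}w\le-\frac25$. In both cases $1/\bar w\in\mathsf D'$. ∎

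We make the monomials an orthonormal basis of $\mathcal P_N$. Let $\mathrm{sv}_1\ge\mathrm{sv}_2$ denote the two largest singular values, and let $|g|$ be the word length in $\Delta_p$.

**5.3.2. Theorem.** There is an absolute constant $C$ with the following property. Let $N\ge1$, let $p\ge CN$ be odd, and let $A=e^{\pi i/p}$. Then there is an $\varepsilon>0$ such that
$$\frac{\mathrm{sv}_2}{\mathrm{sv}_1}\big(\rho_{p,N}(g)\big)\le\varepsilon^{-1}e^{-\varepsilon|g|}\qquad\text{for all }g\in\Delta_p .$$
In particular, $\rho_{p,N}$ is faithful and has discrete image.

By [KLP] and [BPS], this inequality says that $\rho_{p,N}$ is projective Anosov.

*Proof.* Choose $C>30$ such that 5.3.1 holds for $\kappa\le1/C$.

*Normal form.* Put $v=\sigma\tau$ and $\tau'=\sigma\tau^{-1}\sigma$, so that $\tau=\sigma v$ and $\tau'=\sigma v^{-1}$. Write $g$ as a reduced word in $\sigma$ and $v^{\pm1}$, with the least possible number $n$ of letters $v^{\pm1}$. Up to a factor $\sigma$ at either end, $g$ is then a positive word of length $n$ in $\tau$ and $\tau'$.

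This word contains no block $\tau^a$ or $\tau'^a$ with $a>p/2$, since replacing $a$ by $a-p$ would lower $n$. So it consists of $k\ge2n/p$ alternating blocks. By 2.1.3 and 2.2.2, $\rho_{p,N}(g)$ equals
$$G=(JT^{a_1})\cdots(JT^{a_k}),\qquad1\le a_j\le p/2,$$
up to the isometries $S$ and $J$ at the ends.

*Contraction.* Let $\Omega\subset\mathbf P(\mathcal P_N)$ be the set of monic polynomials of degree $N$ with all roots in the interior of $\mathsf D$. It is a bounded domain in an affine chart. Those with all roots in $\mathsf D'$ form a compact subset $\Omega'$. By 5.3.1, each $JT^a$ induces an antiholomorphic map $\varphi:\Omega\to\Omega'$.

We follow Earle and Hamilton [EH]. There is a $\delta>0$, depending only on $\Omega$ and $\Omega'$, such that $\varphi+\delta(\varphi-\varphi(f))$ maps $\Omega$ into itself for every $f\in\Omega$. Hence $\varphi$ contracts the infinitesimal Carathéodory metric of $\Omega$ by the factor $(1+\delta)^{-1}$. On $\Omega'$ this metric is comparable to the Fubini–Study metric. So the Fubini–Study derivative of $G$ at a point $[f]\in\Omega'$ has norm $\eta=O((1+\delta)^{-k})$.

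Normalize $f$ so that $\|f\|=1$. The bound on the derivative says that $G$ differs from its orthogonal projection onto the line $\mathbf C\,Gf$ by at most $\eta\|Gf\|$ in norm. Therefore $\mathrm{sv}_2(G)\le\eta\,\mathrm{sv}_1(G)$. Since $|g|=O(n+1)$, the inequality follows.

*Consequences.* By the inequality, only finitely many $g$ have their image in a given compact set. So the image is discrete and the kernel is finite. The cocompact Fuchsian group $\Delta_p$ has no nontrivial finite normal subgroup. ∎

**5.3.3. Corollary.** Let $p$ be odd and let $A$ be any primitive $2p$-th root of unity. Suppose that the colour $2c$ satisfies $1\le\frac{p-3}2-c\le p/C$. Consider the projective SO(3) quantum representation of the one-holed torus with this colour.

1. Its kernel is generated by the centre and the $p$-th powers of Dehn twists.
2. Its image is not an arithmetic group.
3. Every class $\tau^{a_1}\tau'^{\,a_2}\cdots\tau^{a_{2k-1}}\tau'^{\,a_{2k}}$ with $k\geq1$ and $1\le a_j\le p/2$ has infinite order in it, whatever its length.

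*Proof.* The representations for different $A$ are Galois conjugate, so they have the same kernel. Thus (1) follows from 5.3.2. For (3), apply the contraction estimate above to the powers of the given word.

For (2), suppose that $\Delta_p$ is an arithmetic group. It has no nontrivial solvable normal subgroup. So a surface subgroup of finite index is an arithmetic lattice in an adjoint semisimple Lie group without compact factors. The only such Lie group with a surface group as a lattice is $PSL_2(\mathbf R)$. Hence the $(2,3,p)$ triangle group is an arithmetic Fuchsian group. By Takeuchi's classification [Ta] this forces $p\le30$, which contradicts $p\ge C>30$. ∎
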